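\documentclass[11pt]{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\ff}{\mathfrak f}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\diam}{diam}

\title[Critical percolation and circle packing]{Circle packing does not give
the conformal structure of critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Critical site percolation on a periodic triangulation is expected to have a
conformally invariant scaling limit once the triangulation is drawn with the
right period lattice. Beffara conjectured in 2007 that this lattice is the one
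produced by circle packing. We disprove the conjecture. For an explicit
triangulation with ten vertices per period, no subsequential scaling limit in
the circle packing embedding is even invariant under rotations. For a simple
family of perturbations of the triangular lattice, circle packing predicts a
polynomially small deformation where percolation allows only an exponentially
small one. In the positive direction, we prove Cardy's formula for mesoscopic
triangulations with no box-crossing hypothesis and no relation between their
two scales.
\end{abstract}

\maketitle

\section*{Introduction}

A lattice model of statistical physics is defined by a graph, and does not
depend on how the graph is drawn. Conformal invariance, on the other hand, is a
statement about a drawing: it is destroyed by stretching the plane in one
direction. A universality conjecture for two-dimensional critical models
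therefore has two parts. The first says that some drawing makes the scaling
limit conformally invariant. The second says which one.

If the graph has a rotational symmetry of order at least three, the symmetry
answers the second question. Otherwise one looks for a discrete uniformization
adapted to the model. For the simple random walk this is the harmonic embedding
with isotropic covariance. For critical random-cluster models on isoradial
graphs it is the isoradial embedding; see \cite{HM} for rotational invariance
in that setting. This paper is about the same question for site percolation.

\subsection{Percolation}

Throughout, the vertices of a planar triangulation are colored black or white,
independently and with probability $1/2$ each. Triangulations are simple
graphs. A \emph{discrete quad} is a finite triangulation of the closed disk
with four distinct boundary vertices $a,b,c,d$ in counterclockwise order. It is
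\emph{crossed} if a black path joins the boundary arcs $[a,b]$ and $[c,d]$;
arcs always contain their endpoints. We will often use planar duality: either
the quad is crossed, or a white path joins $[b,c]$ to $[d,a]$, and never both.
This remains true when two consecutive marked vertices coincide.

\subsection{Cardy's formula}

Let $\tau=e^{2\pi i/3}$ and let $\Delta$ be the triangle with vertices
$1,\tau,\tau^2$. A \emph{quad} is a bounded Jordan domain $\Omega$ with four
distinct boundary points $a,b,c,d$ in counterclockwise order. If
$\Phi:\Omega\to\Delta$ is the conformal map sending $a,c,d$ to
$1,\tau,\tau^2$, put
\[
  \ff(\Omega;a,b,c,d)=\frac{|\Phi(b)-1|}{|\tau-1|}.
\]
This is Cardy's function \cite{Cardy}, in Carleson's form. Discrete quads drawn
in the plane \emph{converge} to a quad if the four boundary arcs converge in
the Hausdorff distance. We say that \emph{Cardy's formula holds} for a drawn
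triangulation $\T$ if, whenever discrete quads cut out of $\delta\T$ converge
to a quad as $\delta\to0$, their crossing probabilities converge to its value
of $\ff$.

Smirnov \cite{Smirnov} proved Cardy's formula for the regular triangular
lattice. Recent preprints of OpenAI obtain it for Poisson--Voronoi percolation
and for bond percolation on $\Z^2$; see \cite{OAI} and the references there. In
all these cases, symmetry leaves no choice of drawing.

\subsection{The choice of the embedding}

A triangulation of the plane is \emph{periodic} if it is the universal cover of
a triangulation of the torus. In a periodic drawing, the deck transformations
act by a lattice of translations. Two drawings with the same periods are at
bounded distance from each other, so only the shape of this lattice, its
\emph{modulus}, matters in the scaling limit.

In \cite{Bef08}, Beffara compared the natural candidates for the modulus of
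percolation. Splitting a face into three by a new vertex has no effect on
crossings. It can change the modulus selected by the random walk, which is
therefore the wrong one. It does not change the modulus of the circle packing,
since the new circle fits in an existing interstice. This led to the following
statement.

\begin{conjecture}[Beffara {\cite[Conjecture 12]{Bef08}}]
On every periodic triangulation, site percolation is critical at $1/2$ and has
a scaling limit. The modulus for which this limit is conformally invariant is
that of the circle packing.
\end{conjecture}

A coarse version of the same principle underlies conjectures of Benjamini
\cite{Ben} on packings and square tilings; see also \cite{Peled}.

The only identification of a modulus not forced by symmetry that we know of for
this model is in \cite{Bef13}. There, each face of a periodic triangulation
$\T$ is subdivided into $N^2$ triangles and the result is scaled by $\delta$,
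which gives a \emph{mesoscopic triangulation} $\T_{\delta,N}$. Cardy's formula
is obtained as $\delta\to0$ under two hypotheses: uniform Russo--Seymour--Welsh
estimates, and $N>\delta^{-c}$ for a certain $c>0$. The modulus is that of the
torus obtained by welding equilateral triangles according to $\T$; we denote it
by $\alpha_\T$.

\subsection{Statement of the results}

Our main result is that the conjecture is false. Start from the barycentric
subdivision of the triangular lattice $\Z+e^{i\pi/3}\Z$. The midpoint of each
edge is a vertex of degree four. For each horizontal edge, replace this vertex
by a wheel with four spokes, joining each rim vertex of the wheel to two
consecutive neighbors of the removed vertex. Call the result $\T_\star$.

For a drawn triangulation and a closed rectangle $R$ with a distinguished pair
of opposite sides, let $\pi_\delta(R)$ be the probability that the black
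subgraph, scaled by $\delta$, contains a curve in $R$ joining these two sides.
The distance between them is the \emph{length} of $R$, and its other dimension
is its \emph{width}.

\begin{theorem}\label{thm:main}
Draw $\T_\star$ by its circle packing. There is no sequence $\delta_j\to0$
along which $\pi_{\delta_j}(R)$ converges, for every rectangle $R$, to a limit
depending only on the length and width of $R$. In particular, percolation on
$\T_\star$ has no conformally invariant scaling limit for the circle packing
modulus, even along a subsequence.
\end{theorem}

The proof is elementary, and assumes nothing about the existence of a limit.
The insertion of the wheels is invisible to percolation, which keeps the
threefold symmetry of the lattice, but it breaks that symmetry for the circle
packing.

The second result shows that the disagreement does not depend on such a
coincidence. Let $\cL_n$ be obtained from the triangular lattice by erasing
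each horizontal edge, and joining the two vertices opposite to it by a path
with $n$ new vertices, each adjacent to both ends of the erased edge. Up to
similarity, every modulus is obtained from the equilateral one by a map
$z\mapsto z+\mu\bar z$ with $|\mu|<1$.

\begin{theorem}\label{thm:ladder}
There is an absolute constant $C$ such that, if Cardy's formula holds for
$\cL_n$ with the modulus given by $\mu$, then $|\mu|\le C\,2^{-n/2}$. The
circle packing of $\cL_n$ has $|\mu|\sim\pi^2/(3n^2)$. Hence Cardy's formula
fails in the circle packing of $\cL_n$ for all but finitely many $n$.
\end{theorem}

The estimate behind Theorem~\ref{thm:ladder} also removes both hypotheses from
the theorem of \cite{Bef13}.

\begin{theorem}\label{thm:meso}
Let $\T$ be any periodic triangulation, drawn with periods $1$ and
$\alpha_\T$. Let $\delta_n\to0$ and $N_n\to\infty$, at arbitrary rates. If
discrete quads cut out of $\T_{\delta_n,N_n}$ converge to a quad, then their
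crossing probabilities converge to its value of $\ff$.
\end{theorem}

Theorems~\ref{thm:ladder} and~\ref{thm:meso} rest on an orthogonality relation,
valid on every finite triangulation, which is due to OpenAI
\cite[Section 2.1]{OAI}. It is not needed for Theorem~\ref{thm:main}.

\subsection{Plan of the article}

Section~\ref{sec:tiles} describes how percolation and circle packing each see a
triangulated quadrilateral. Section~\ref{sec:counter} proves
Theorem~\ref{thm:main}. In Section~\ref{sec:equi} we establish an inequality
for crossing probabilities on an arbitrary triangulated disk, and deduce
Theorems~\ref{thm:meso} and~\ref{thm:ladder}. Section~\ref{sec:remarks}
discusses what is left open. Two appendices contain the proof of the
orthogonality relation and two lemmas on conformal maps.

\section{Tiles and circle packings}\label{sec:tiles}

\subsection{Tiles}

A \emph{tile} is a finite triangulation of the disk whose boundary is a
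$4$-cycle, with \emph{corners} $\mathsf E,\mathsf N,\mathsf W,\mathsf S$ in
this order. Its \emph{parameter} $q$ is the probability that $\mathsf E$ and
$\mathsf W$ are joined by a path whose intermediate vertices are all black and
interior to the tile. By duality and color symmetry, the corresponding
probability for $\mathsf N$ and $\mathsf S$ is $1-q$. We use three tiles.
\begin{itemize}
\item The \emph{hub} has one interior vertex, adjacent to the four corners. Its
parameter is $1/2$.
\item The \emph{wheel} has four interior vertices
$x_{\mathsf{NE}},x_{\mathsf{NW}},x_{\mathsf{SW}},x_{\mathsf{SE}}$ forming a
cycle, each adjacent to the two corners in its name, and a fifth one adjacent
to these four. It is invariant under a quarter turn, so $q=1-q=1/2$.
\item The \emph{ladder} of length $n$ is a path from $\mathsf N$ to $\mathsf S$
with $n$ intermediate vertices, all adjacent to $\mathsf E$ and $\mathsf W$.
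Here $1-q=2^{-n}$.
\end{itemize}

Let $K$ be a plane graph whose faces are bounded by $4$-cycles, and glue a tile
$Q_f$ of parameter $q_f$ into each face $f$. We compare percolation on the
resulting triangulation with the \emph{random diagonal model} on $K$. In this
model the vertices of $K$ are colored as usual and, independently, each face
$f$ receives a diagonal $\xi_f$, equal to $\mathsf{EW}$ with probability $q_f$
and to $\mathsf{NS}$ otherwise. The idea that a vertex of degree four acts as a
random edge is classical, and is used for instance in \cite{Bef08}. The same is
true of any tile.

\begin{lemma}\label{lem:tile}
The two models can be coupled so that the vertices of $K$ have the same colors
in both and, for each face $f$, two corners of $f$ are joined by a
monochromatic path in $Q_f$ if and only if they are joined by a monochromatic
path in $\partial f\cup\xi_f$.
\end{lemma}

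\begin{proof}
Color the triangulation. Let $\xi_f=\mathsf{EW}$ if $\mathsf E$ and $\mathsf W$
are joined by a path whose intermediate vertices are interior to $Q_f$ and have
the color of $\mathsf E$, and let $\xi_f=\mathsf{NS}$ otherwise. Given the
colors on $K$, the $\xi_f$ are independent, and $\xi_f=\mathsf{EW}$ has
probability $q_f$ by color symmetry. So the $\xi_f$ have the required law and
are independent of the colors on $K$.

If the colors of the corners of $f$ do not alternate, any two corners of the
same color are already joined along $\partial f$. If they alternate, duality
says that exactly one pair of opposite corners is joined by a monochromatic
path in $Q_f$, and this pair is $\xi_f$.
\end{proof}

\subsection{Circle packings}

A circle packing of a triangulation is a family of closed disks with disjoint
interiors, indexed by the vertices, such that two disks are tangent exactly
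when the vertices are adjacent. We use the Koebe--Andreev--Thurston theorem in
the following form \cite{CdV,Ste}. \emph{Every periodic triangulation has a
doubly periodic circle packing, unique up to similarity, and joining the
centers of tangent disks by segments gives a periodic drawing.}

By uniqueness, a graph automorphism that normalizes the group of periods is
induced by a similarity mapping the packing onto itself. This similarity is an
isometry, because the radii take finitely many values.

\subsection{Packing the ladders}

The non-horizontal edges of the triangular lattice cut the plane into rhombi,
and $\cL_n$ is obtained by gluing a ladder into each of them. Its packing is a
Steiner chain, the simplest case of Brooks's packings of a quadrilateral
\cite{Brooks}.

\begin{lemma}\label{lem:steiner}
The circle packing of $\cL_n$ has $|\mu|\sim\pi^2/(3n^2)$ as $n\to\infty$.
\end{lemma}

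\begin{proof}
The disks at the vertices of the triangular lattice are translates of each
other; give them radius $1$. The corners of a ladder then form a rhombus of
side $2$. Put $\mathsf E,\mathsf W$ at $\pm c$, where $c>1$, and
$\mathsf N,\mathsf S$ at $\pm i\sqrt{4-c^2}$. The $n+2$ disks of the path from
$\mathsf N$ to $\mathsf S$ are tangent to those of $\mathsf E$ and $\mathsf W$,
so they are centered on the imaginary axis. Their vertical diameters tile the
segment $[-iY,iY]$, where $Y=1+\sqrt{4-c^2}$.

Let $t=\sqrt{c^2-1}$. The map $z\mapsto(t+z)/(t-z)$ sends the circles of
$\mathsf E$ and $\mathsf W$ to the circles of radii $c+t$ and $c-t$ around $0$,
and sends $iy$ to $e^{2i\arctan(y/t)}$. Each of the $n+2$ disks becomes a disk
of radius $t$ centered at distance $c$ from $0$. Such a disk contains an arc of
the unit circle of length $2\psi$, where $\cos\psi=1/c$. Therefore
\[
  (n+2)\,\psi=2\arctan(Y/t).
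\]
The right side is less than $\pi$, so $\psi\to0$. Then $t\to0$, so the right
side tends to $\pi$. This gives $c-1\sim\pi^2/(2n^2)$.

The equilateral drawing corresponds to $c=1$. The linear map taking its periods
to those of the packing is diagonal, with entries $c$ and
$c'=\sqrt{(4-c^2)/3}$. Hence $|\mu|=(c-c')/(c+c')\sim\frac23(c-1)$.
\end{proof}

\section{A counterexample}\label{sec:counter}

\subsection{Setup and notation}

Call the vertices of the triangular lattice \emph{large} and the centers of its
faces \emph{small}. Let $K$ be the graph joining each small vertex to the three
large vertices of its face. Its faces are quadrilaterals, one for each edge of
the triangular lattice. In each of them we call $\mathsf E,\mathsf W$ the large
corners and $\mathsf N,\mathsf S$ the small ones. The triangulation $\T_\star$
has a wheel in each face coming from a horizontal edge, and a hub in every
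other face. It has ten vertices per period and degrees at most $14$. Its
quotient by three times the period lattice is a simple triangulation of the
torus.

A periodic drawing of $\T_\star$ is \emph{equilateral} if the three large
neighbors of a small vertex form an equilateral triangle.
Theorem~\ref{thm:main} follows from the next two propositions.

\subsection{The modulus of the circle packing}

\begin{proposition}\label{prop:pack}
The circle packing of $\T_\star$ is not equilateral.
\end{proposition}

\begin{proof}
The reflections of the triangular lattice in a horizontal edge and in its
perpendicular bisector are automorphisms of $\T_\star$. They are therefore
realized by isometries of the packing. The disks of the large vertices are
translates of each other, with a common radius $r$. The first reflection
exchanges the two translation classes of small vertices, so their disks have a
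common radius $s$. All edges of $K$ have length $r+s$.

Suppose the packing is equilateral. Each small vertex is equidistant from its
three large neighbors, so it is the center of their triangle. All faces of $K$
are then congruent rhombi. In coordinates along the diagonals, $\mathsf E$ and
$\mathsf W$ are at $(\pm a,0)$, and $\mathsf N$ and $\mathsf S$ at $(0,\pm b)$,
with
\[
  a=\sqrt3\,b .
\]

In a face containing a hub, the interior disk is equidistant from $\mathsf E$
and $\mathsf W$, and from $\mathsf N$ and $\mathsf S$. It is thus centered at
the origin, and its radius $h$ satisfies
\begin{equation}\label{eq:hub}
  a=r+h,\qquad b=s+h .
\end{equation}

In a face containing a wheel, the reflections in the two diagonals preserve the
packing and permute the four disks of the rim. These have a common radius $u$,
and each is tangent to its two mirror images. Their centers are therefore
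$(\pm u,\pm u)$. The vertex $x_{\mathsf{NE}}$ is at $(u,u)$, since otherwise
one of its edges to $\mathsf E$ and $\mathsf N$ would cross its own mirror
image. Tangency with the disks of $\mathsf E$ and $\mathsf N$ gives
\begin{equation}\label{eq:wheel}
  (a-u)^2+u^2=(r+u)^2,\qquad (b-u)^2+u^2=(s+u)^2 .
\end{equation}
Substituting \eqref{eq:hub} into \eqref{eq:wheel}, we get
\[
  2r\,(2u-h)=(h-u)^2=2s\,(2u-h).
\]
If $h=2u$, this forces $u=0$, which is impossible. So $r=s$, and then $a=b$ by
\eqref{eq:hub}. This contradicts $a=\sqrt3\,b$.
\end{proof}

\subsection{The hidden symmetry of percolation}

\begin{proposition}\label{prop:sym}
Consider a periodic drawing of $\T_\star$ which is not equilateral. There is no
sequence $\delta_j\to0$ along which $\pi_{\delta_j}(R)$ converges, for every
rectangle $R$, to a limit depending only on its length and width.
\end{proposition}

\begin{proof}
Suppose there is such a sequence, and let $f(\ell,w)$ be the limit for length
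$\ell$ and width $w$. It is nonincreasing in $\ell$ and nondecreasing in $w$.

\emph{Step 1: a linear symmetry.} The hub and the wheel both have parameter
$1/2$. By Lemma~\ref{lem:tile}, percolation on $\T_\star$ is coupled with the
model on $K$ in which every diagonal is fair. The law of the latter is
invariant under the automorphism $\rho$ of $K$ given by the rotation of angle
$2\pi/3$ about a large vertex.

Let $A$ be the real-linear map by which $\rho$ acts on the periods of our
drawing. Identifying vertices of $K$ with their positions, $\rho(v)-Av$ is
periodic in $v$, hence bounded. We have $A^3=I$, so $\det A=1$. Moreover $A$
permutes cyclically the three side vectors of a triangle of large vertices.
Since this triangle is not equilateral, $A$ is not an isometry. Its singular
values are thus $\kappa$ and $1/\kappa$ with $\kappa>1$.

Consider a black path in $\T_\star$. Between consecutive visits to $K$ it stays
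in one tile, and by Lemma~\ref{lem:tile} each such piece can be replaced by a
black path of the diagonal model in the same face. The converse holds as well.
So we can pass to the diagonal model, apply $\rho$, and return to $\T_\star$.
This gives a coupling of two percolations on $\T_\star$ with the following
property: for each sufficiently long black path $\gamma$ in the first, the
second contains a black path within bounded distance of $A\gamma$, uniformly up
to reparametrization.

For a rectangle $R$, let $R^\eta$ be the concentric rectangle with the same
axes, with length smaller by $\eta$ and width larger by $\eta$. A curve close
enough to a crossing of $R$ contains a crossing of $R^\eta$. Take the length of
$R$ along the direction that $A$ expands by $\kappa$. Then $AR^\eta$ is again a
rectangle, and $\pi_\delta(R)\le\pi_\delta(AR^\eta)$ for all small $\delta$.
Fix $\kappa'\in(1,\kappa)$. Choosing $\eta$ small and using monotonicity, we
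obtain
\begin{equation}\label{eq:stretch}
  f(\ell,w)\le f(\kappa'\ell,\,w/\kappa')\qquad\text{for all }\ell,w>0 .
\end{equation}

\emph{Step 2: two bounds from duality.} Apply duality in discrete quads
converging to $[-\frac14,\frac54]\times[\frac14,\frac{11}4]$. For small
$\delta$, there is either a black horizontal crossing of $[0,1]\times[0,3]$ or
a white vertical crossing of $[-\frac12,\frac32]\times[\frac12,\frac52]$. Hence
$f(1,3)+f(2,2)\ge1$. Since $f(2,2)\le f(1,3)$, we get $f(1,3)\ge1/2$.

A black crossing of a rectangle of length $3w$ and width $w$ is incompatible
with a white crossing of its image under a quarter turn about its center. So
$f(3w,w)\le1/2$. A crossing of length $7w$ contains crossings of two such
rectangles at distance $w$ from each other, and these are independent events
for small $\delta$. Hence $f(7w,w)\le1/4$ for every $w$.

\emph{Step 3: conclusion.} Iterating \eqref{eq:stretch} gives
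$1/2\le f(1,3)\le f(\kappa'^{\,k},3\kappa'^{\,-k})$ for all $k$. The right side
is at most $1/4$ once $\kappa'^{\,2k}\ge21$, a contradiction.
\end{proof}

\section{Almost equilateral triangulations}\label{sec:equi}

\subsection{The main estimate}

Let $G$ be a finite triangulation of the closed disk, with three distinct
boundary vertices $a_0,a_1,a_2$ in counterclockwise order. Indices are taken
modulo $3$, and $I_k=[a_k,a_{k+1}]$. For $u\in I_k$, let $p_k(u)$ be the
probability that a black path joins $[a_k,u]$ to $I_{k+1}$. Let $\nu_k$ be the
probability measure on the vertices of $I_k$ such that
\[
  \nu_k([a_k,u])=p_k(u)\qquad\text{for }u\in I_k\setminus\{a_{k+1}\}.
\]

For a complex function $g$ on the vertices, and a face $t$ with vertices
$v_0,v_1,v_2$ in counterclockwise order, put
\[
  \db g(t)=g(v_0)+\tau g(v_1)+\tau^2g(v_2).
\]
Its modulus does not depend on the choice of $v_0$. It vanishes when $g$ maps
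$t$ to a positively oriented equilateral triangle. This is the defect that
obstructs Smirnov's argument in \cite{Bef08,Bef13}.

\begin{proposition}\label{prop:ineq}
For every such $G$ and every $g$,
\[
  \Bigl|\sum_{k=0}^2\tau^k\int g\,d\nu_k\Bigr|
  \le\Bigl(\sum_{t}|\db g(t)|^2\Bigr)^{1/2}+3\max_{uu'}|g(u)-g(u')|,
\]
where the sum is over the faces of $G$ and the maximum over its boundary edges.
\end{proposition}

The proof uses Smirnov's observable in the loop form of \cite{KS}. As in
\cite{OAI}, we write it as a scalar product with a vector attached to a closing
triangle.

\subsection{The observable}

Let $S$ be a finite triangulation of the oriented sphere, and $\Gamma$ its
dual, seen as a topological graph. We identify the edges of $S$ and $\Gamma$.
In a coloring of $S$, the edges with endpoints of different colors form
disjoint circuits of $\Gamma$, called \emph{interfaces}.

Consider the triples $(\omega,L,C)$, where $\omega$ is a coloring, $L$ is an
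interface of $\omega$, and $C$ is a connected component of $\Gamma\setminus L$;
the vertices of $L$ are removed along with its edges. Complex functions of
these triples form a Hilbert space, with
\[
  \langle X,Y\rangle=E\sum_{(L,C)}X\,\overline Y .
\]
For an edge $e$, let $H(e)$ be the indicator that the interior of $e$ lies in
$C$. For a face $t$ of $S$ with sides $e_0,e_1,e_2$ in positive order, let
$Z_t=\sum_j\tau^jH(e_j)$. If $L$ avoids $t$, then $Z_t=0$. If $L$ passes
through $t$ and misses $e_j$, then $Z_t=\tau^j$ on the component containing
$e_j$, and $Z_t=0$ on the others.

\begin{lemma}[OpenAI {\cite[Section 2.1]{OAI}}]\label{lem:orth}
We have $\langle Z_t,Z_t\rangle=3/4$, and $\langle Z_t,Z_{t'}\rangle=0$ for
$t\ne t'$.
\end{lemma}

The proof is recalled in Appendix~\ref{app:orth}. The conjugate vectors
$\overline{Z_t}$ satisfy the same relations.

Now complete $G$ to a sphere $S$ by adding three mutually adjacent vertices
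$A_0,A_1,A_2$, with $A_k$ adjacent to every vertex of $I_k$. The new faces are
one face $A_kuu'$ for each edge $uu'$ of $I_k$, the three faces
$A_{k-1}A_ka_k$, and the face $o=A_0A_1A_2$. Let $\epsilon_k$ be the edge
$A_{k-1}A_k$. The sides of $o$ in positive order are
$\epsilon_0,\epsilon_2,\epsilon_1$, so $Z_o=\sum_k\tau^{-k}H(\epsilon_k)$.
Define
\[
  F(e)=4\,\langle H(e),Z_o\rangle=\sum_k\tau^kh_k(e).
\]
Here $h_k(e)$ is the probability that $e$ and $\epsilon_k$ lie in the same
component of $\Gamma\setminus L$, where $L$ is the interface through $o$, given
that $A_{k+1}$ is black and $A_{k-1},A_k$ are white.

Let $t\ne o$. Lemma~\ref{lem:orth} gives $\sum_j\tau^jF(e_j)=0$, so we can
write
\begin{equation}\label{eq:holo}
  F(e_j)=c_t+\tau^jD_t,\qquad
  D_t=\tfrac13\sum_j\tau^{-j}F(e_j)=\tfrac43\langle\overline{Z_t},Z_o\rangle .
\end{equation}
By Bessel's inequality for the family $(\overline{Z_t})$,
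\begin{equation}\label{eq:bessel}
  \sum_{t\neq o}|D_t|^2\le1 .
\end{equation}

\begin{lemma}\label{lem:bdry}
We have $F(\epsilon_k)=\tau^k$, and
$F(A_ku)=\tau^k+(\tau^{k+1}-\tau^k)\,p_k(u)$ for $u\in I_k$.
\end{lemma}

\begin{proof}
The edge $\epsilon_k$ lies on $L$ under the conditionings that define
$h_{k\pm1}$. This gives the first formula.

Let $e=A_ku$. Under the conditioning that defines $h_{k+2}$, the interface $L$
separates $A_k$ from $\epsilon_{k+2}$, and $e$ is either on $L$ or on the side
of $A_k$. So $h_{k+2}(e)=0$.

Next take the conditioning that defines $h_k$. Then $L$ consists of the edges
between the black cluster $B$ of $A_{k+1}$ and the white cluster of $A_k$. If
$B$ misses $[a_k,u]$, the dual path from $\epsilon_k$ to $e$ that turns around
$A_k$ along this arc avoids $L$. Suppose instead that $B$ contains some
$u'\in[a_k,u]$. Then $A_ku'$ is an edge of $L$, and if $u'=u$ then $e$ is in no
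component. If $u'\neq u$, a simple black path from $A_{k+1}$ to $u'$, together
with the edges $u'A_k$ and $A_kA_{k+1}$, forms a cycle separating $e$ from
$\epsilon_k$. The component of $\epsilon_k$ cannot cross this cycle: two of its
edges belong to $L$, and the others are on the black side of $L$. Hence
$h_k(e)=1-p_k(u)$.

By the mirror argument, $1-h_{k+1}(e)$ is the probability that a black path
joins $[u,a_{k+1}]$ to $I_{k-1}$. By duality and color symmetry, this
probability is $1-p_k(u)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
For a face $t\ne o$ with vertices $v_0,v_1,v_2$ in positive order, let $e_j$ be
the side opposite to $v_j$. By \eqref{eq:holo}, the increment of $F$ across $t$
when turning positively around $v_j$ is
\[
  J(t,v_j)=F(e_{j+1})-F(e_{j+2})=i\sqrt3\,\tau^jD_t .
\]
The three increments in a face have the same modulus and sum to zero. The
increments around a vertex $v$ of $G$ also sum to zero. Multiplying this last
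identity by $g(v)$ and summing over $v$ gives
\begin{equation}\label{eq:stokes}
  i\sqrt3\sum_{t\subset G}D_t\,\db g(t)
  +\sum_{t\not\subset G}\ \sum_{v\in t\cap G}g(v)J(t,v)=0 .
\end{equation}

Consider the second sum. A face $t=A_{k-1}A_ka_k$ contributes
\[
  -g(a_k)\bigl(J(t,A_{k-1})+J(t,A_k)\bigr).
\]
A face $t=A_kuu'$, with $u$ before $u'$ on $I_k$, contributes
\[
  -g(u')J(t,A_k)+\bigl(g(u)-g(u')\bigr)J(t,u).
\]
Turning positively around $A_k$, one meets the vertices of $I_k$ in reverse
order. So by Lemma~\ref{lem:bdry}, $-J(t,A_k)=\tau^k(\tau-1)\,m_k(t)$, where
$m_k(t)$ equals
\[
  p_k(a_k),\qquad p_k(u')-p_k(u),\qquad 1-p_k(a_{k+1})
\]
for the faces $A_{k-1}A_ka_k$, $A_kuu'$ and $A_kA_{k+1}a_{k+1}$ respectively.
Placed at $a_k$, $u'$ and $a_{k+1}$, these masses make up $\nu_k$. The second
sum in \eqref{eq:stokes} is therefore
$(\tau-1)\sum_k\tau^k\int g\,d\nu_k$, up to an error of modulus at most
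$3\sqrt3\max|g(u)-g(u')|$. The first sum is bounded by the Cauchy--Schwarz
inequality and \eqref{eq:bessel}. Since $|\tau-1|=\sqrt3$, the result follows.
\end{proof}

\subsection{A criterion for Cardy's formula}

Let $\Omega$ be a bounded Jordan domain with three boundary points
$a_0,a_1,a_2$ in counterclockwise order, and let $\Phi:\Omega\to\Delta$ be the
conformal map with $\Phi(a_k)=\tau^k$. Write $\lambda_k$ for the probability
measure on $[a_k,a_{k+1}]$ that $\Phi$ maps to normalized length. Thus
$\lambda_k([a_k,u])=\ff(\Omega;a_k,u,a_{k+1},a_{k+2})$.

\begin{proposition}\label{prop:criterion}
Let $(\Omega;a,b,c,d)$ be a quad. Let $G_n$ be discrete quads, and $z_n$
uniformly bounded complex functions on their vertices. Assume that $z_n$ maps
each of the four boundary arcs of $G_n$ to within distance $o(1)$ of the
corresponding arc of $\partial\Omega$, and that
\[
  \sum_t\Bigl(|\db z_n(t)|^2+\diam\bigl(z_n(t)\bigr)^4\Bigr)\longrightarrow0 .
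\]
Then the crossing probability of $G_n$ converges to $\ff(\Omega;a,b,c,d)$.
\end{proposition}

\begin{proof}
Take $(a_0,a_1,a_2)=(a,c,d)$, in $\Omega$ and in $G_n$. Along a subsequence,
the images under $z_n$ of the three measures $\nu_k$ of $G_n$ converge weakly
to probability measures $\nu_k^\infty$ on the arcs $[a_k,a_{k+1}]$ of
$\partial\Omega$. If $P$ is a polynomial, Taylor's formula and
$1+\tau+\tau^2=0$ give
\[
  |\db(P\circ z_n)(t)|\le C_P\bigl(|\db z_n(t)|+\diam(z_n(t))^2\bigr).
\]
The hypothesis also implies that the diameters tend to $0$ uniformly. So
Proposition~\ref{prop:ineq}, applied to $P\circ z_n$, yields
$\sum_k\tau^k\int P\,d\nu_k^\infty=0$. By Lemma~\ref{lem:unique} in
Appendix~\ref{app:conf}, $\nu_k^\infty=\lambda_k$.

The crossing probability of $G_n$ is $\nu_0([a,b])$. This mass is sent close to
the arc $[a,b]$ of $\partial\Omega$, and the rest of $\nu_0$ close to $[b,c]$.
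As $\lambda_0$ has no atom at $b$, the crossing probability tends to
$\lambda_0([a,b])=\ff(\Omega;a,b,c,d)$. The limit does not depend on the
subsequence.
\end{proof}

\subsection{Mesoscopic triangulations}

\begin{proof}[Proof of Theorem~\ref{thm:meso}]
Let $M$ be the Riemann surface obtained by welding unit equilateral triangles
according to $\T$. Let $\varphi:M\to\C$ be its uniformization with periods $1$
and $\alpha_\T$. The faces of the subdivided triangulation are equilateral
triangles of side $1/N$ in $M$. By periodicity, $\varphi$ stays within bounded
distance of the given drawing, uniformly in $N$. Hence $z_n=\delta_n\varphi$
satisfies the boundary hypothesis of Proposition~\ref{prop:criterion}.

Away from the vertices of $\T$, the map $\varphi$ is holomorphic in the flat
coordinate $\zeta$. Near a vertex of degree $d$, it is a holomorphic function
of $\zeta^{6/d}$. Let $\beta$ be the smaller of $1$ and the minimum of $6/d$
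over all vertices. At distance $r$ from the nearest vertex of $\T$, we have
$|\varphi'|\le Cr^{\beta-1}$ and $|\varphi''|\le Cr^{\beta-2}$.

For each $k\ge1$, one period contains $O(k)$ small faces whose distance to the
vertices of $\T$ lies in $[(k-1)/N,k/N)$, and only $k=O(N)$ occurs. For such a
face,
\[
  \diam\varphi(t)\le CN^{-\beta}k^{\beta-1},\qquad
  |\db\varphi(t)|\le CN^{-\beta}k^{\beta-2}.
\]
For faces touching a vertex of $\T$, both bounds follow by integrating
$\varphi'$. For the others, the second bound is Taylor's formula, whose
constant and linear terms cancel on an equilateral triangle. Summing over one
period, for $N\geq2$,
\begin{equation}\label{eq:defect}
  \sum_t|\db\varphi(t)|^2\le CN^{-2\beta}\log N,\qquad
  \sum_t\diam(\varphi(t))^4\le C .
\end{equation}
The discrete quads meet $O(\delta_n^{-2})$ periods. The sum in
Proposition~\ref{prop:criterion} is therefore
$O(N_n^{-2\beta}\log N_n+\delta_n^2)$, which tends to $0$.
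\end{proof}

\subsection{Ladders}

For $|\mu|<1$, let $\Delta_\mu$ be the image of $\Delta$ under
$z\mapsto z+\mu\bar z$, marked at the images of $1,\tau,\tau^2$. Let
$\lambda_k^\mu$ be its measures $\lambda_k$, pulled back to the sides of
$\Delta$ by this linear map.

\begin{proof}[Proof of Theorem~\ref{thm:ladder}]
The statement about the packing is Lemma~\ref{lem:steiner}. For the bound on
$\mu$, let $G_m$ be the union of the ladders of $\cL_n$ whose lowest corner is
$je^{i\pi/3}+j'e^{2i\pi/3}$, with $j,j'\ge0$ and $j+j'<m$. This is a
triangulated disk. Mark it at $0$, $me^{i\pi/3}$ and $me^{2i\pi/3}$, and let
$g$ be the similarity sending these points to $1,\tau,\tau^2$.

All boundary vertices of $G_m$ belong to the triangular lattice. By
Lemma~\ref{lem:tile}, the measures $\nu_k$ of $G_m$ are the averages of those
of a random triangulation. In it, each rhombus independently receives its
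vertical diagonal with probability $2^{-n}$, and its horizontal diagonal
otherwise. The faces along a horizontal diagonal are equilateral, so
$\db g=0$ there. On the others $|\db g|\le C/m$. There are at most $m^2$
rhombi, so the expectation of $\sum_t|\db g(t)|^2$ is at most $C2^{-n}$. Apply
Proposition~\ref{prop:ineq} to each realization and average. By Jensen's
inequality,
\[
  \Bigl|\sum_k\tau^k\int g\,d\nu_k\Bigr|\le C2^{-n/2}+C/m .
\]

Suppose that Cardy's formula holds for $\cL_n$ with the modulus given by $\mu$.
The distribution functions of the $\nu_k$ are crossing probabilities. So, as
$m\to\infty$, the images of the $\nu_k$ under $g$ converge weakly to
$\lambda_k^{\mu'}$, where $\mu'$ is the coefficient $\mu$ read in the rotated
coordinate $g$. In particular $|\mu'|=|\mu|$. We obtain
$|\sum_k\tau^k\int z\,d\lambda_k^{\mu'}|\le C2^{-n/2}$, and
Lemma~\ref{lem:bary} in Appendix~\ref{app:conf} gives $|\mu|\le C2^{-n/2}$.
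\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The mechanism behind Theorem~\ref{thm:main} is that percolation sees a tile
through a single number, whereas a circle packing sees a relation between the
radii of the four corners and the shape of their quadrilateral. The hub and the
wheel have the same number. By \eqref{eq:hub} and \eqref{eq:wheel}, their
relations agree on a rhombus only when it is a square. Any correct rule for the
modulus must be invariant under replacing a tile by another one with the same
parameter. This requirement is stronger than the invariance under splitting a
face, which suggested circle packing.

The discrepancy for $\T_\star$ is small. A numerical solution of the tangency
equations, which plays no role in the proof, gives a ratio of about $1.002$
between the horizontal and slanted periods. It would be hard to detect by
simulation.

We have not proved that a scaling limit exists on $\T_\star$.
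Proposition~\ref{prop:sym} only shows that a conformally invariant limit would
require the equilateral modulus. Nor do we offer a formula to replace the
conjecture. What Proposition~\ref{prop:ineq} gives is an enclosure. For
instance, the proof of Theorem~\ref{thm:ladder}, applied with
\eqref{eq:defect}, shows that if Cardy's formula holds on $\T_{1,N}$ for some
modulus, then this modulus differs from $\alpha_\T$ by a coefficient
$|\mu|=O(N^{-\beta}\sqrt{\log N})$.

Finally, our examples do not contradict the coarse conjectures of Benjamini
\cite{Ben}, which ask only for crossing probabilities bounded away from $0$. It
remains plausible that the modulus of percolation is always within a universal
bounded distance of that of the circle packing. Proposition~\ref{prop:ineq}
does not give this, because its right side counts a vertex once for each
incident face, and so is of no use near vertices of very large degree.

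\appendix

\section{The orthogonality relation}\label{app:orth}

For completeness we give the proof of Lemma~\ref{lem:orth}. The argument is
that of \cite[Section 2.1]{OAI}.

A face $t$ lies on an interface with probability $3/4$, and then $Z_t$ has one
nonzero coordinate, of modulus $1$. This gives the norm.

The union of the interfaces is a uniform even subgraph of $\Gamma$. Choose
distinct points $x,x'$ inside edges $e,e'$, and subdivide $\Gamma$ at these
points. Consider a uniform subgraph having odd degree exactly at $x$ and $x'$.
Such subgraphs form a coset of the even ones. Since $\Gamma$ is trivalent, each
consists of a path from $x$ to $x'$ and of circuits, all disjoint. A given
circuit $L$ can be one of these only if $x$ and $x'$ are in the same component
of $\Gamma\setminus L$. In that case, adding modulo $2$ a fixed path from $x$
to $x'$ in this component shows that $L$ occurs with the same probability as in
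the even subgraph. Summing over $L$, we see that
$\langle H(e),H(e')\rangle$ is the expected number of circuits in the subgraph
with odd degrees at $x$ and $x'$.

Let $t\ne t'$. Take small disjoint disks around these two vertices of $\Gamma$.
Inside them, choose points $x_j$ and $x'_k$ on the edges at $t$ and $t'$,
numbered in positive order. Let $\eta$ be a uniform subgraph with odd degree
exactly at $t$ and $t'$. Adding the segments $tx_j$ and $t'x'_k$ modulo $2$
gives a uniform subgraph with odd degrees at $x_j$ and $x'_k$. Let $n(j,k)$ be
its number of circuits. Then
\[
  \langle Z_t,Z_{t'}\rangle=E\sum_{j,k}\tau^{j-k}n(j,k),
\]
and we claim that the sum vanishes for each $\eta$.

If $\eta$ has degree $1$ at $t$, then $n(j,k)$ does not depend on $j$, and the
sum is zero. The same holds at $t'$. Suppose both degrees are $3$. Outside the
disks, $\eta$ has either one or three paths joining one disk to the other.

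If there is one path, it uses edges $j_0$ and $k_0$, and the two remaining
edges at each disk are joined to each other. Then
$n(j,k)=\mathrm{const}+\mathbf 1_{j=j_0}+\mathbf 1_{k=k_0}$, and the sum is
zero.

If there are three paths, planarity forces them to join edge $j$ to edge
$l-j$, for some $l$ modulo $3$. Then
$n(j,k)=\mathrm{const}+\mathbf 1_{k=l-j}$, and the sum is
$\tau^{-l}\sum_j\tau^{2j}=0$.

\section{Two lemmas on conformal maps}\label{app:conf}

\begin{lemma}\label{lem:unique}
Let $(\Omega;a_0,a_1,a_2)$ be a marked Jordan domain, and let $\nu_k$ be
probability measures on the arcs $[a_k,a_{k+1}]$. If
$\sum_k\tau^k\int P\,d\nu_k=0$ for every polynomial $P$, then
$\nu_k=\lambda_k$ for each $k$.
\end{lemma}

\begin{proof}
The $\lambda_k$ satisfy the same identity, by Cauchy's theorem in $\Delta$. By
Mergelyan's theorem, the identity extends to all functions continuous on
$\overline\Omega$ and holomorphic in $\Omega$. Transport the signed measures
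$\sigma_k=\nu_k-\lambda_k$ to the unit circle by a Riemann map. Then
$\sum_k\tau^k\sigma_k$ annihilates $\zeta^m$ for all $m\ge0$.

Define $f(\zeta)=\tau^k\sigma_k([a_k,\zeta])$ for $\zeta$ inside the $k$-th
arc. Each $\sigma_k$ has total mass $0$, so $f$ is a bounded primitive of
$\sum_k\tau^k\sigma_k$ on the circle. Its Fourier coefficients of negative
index vanish, so it is the boundary value of a bounded holomorphic function in
the disk. Now $f^3$ is real almost everywhere on the circle, hence constant,
and so $f$ is constant. The constant lies in both $\mathbb R$ and
$\tau\mathbb R$, so it is $0$. Thus each $\sigma_k$ vanishes.
\end{proof}

\begin{lemma}\label{lem:bary}
There is $c>0$ such that
$\bigl|\sum_k\tau^k\int z\,d\lambda_k^\mu\bigr|\ge c|\mu|$ for all $|\mu|<1$.
\end{lemma}

\begin{proof}
Call the sum $B(\mu)$. Let $w=z+\mu\bar z$, so that
$z=(w-\mu\bar w)/(1-|\mu|^2)$. Let $\Phi:\Delta_\mu\to\Delta$ be the conformal
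map respecting the vertices. By the theorems of Cauchy and Stokes,
\[
  (\tau-1)B(\mu)=\oint_{\partial\Delta_\mu}z\,d\Phi
  =\frac{-2i\mu}{1-|\mu|^2}\iint_{\Delta_\mu}\Phi'(w)\,dA(w).
\]
The map $z\mapsto w$ turns every direction by less than $\pi/2$. By the
Schwarz--Christoffel formula, $\arg\Phi'$ is a bounded harmonic function, equal
on each side to minus the angle by which that side was turned. Hence
$\operatorname{Re}\Phi'>0$. The same formula shows that the double integral is
continuous in $\mu$. So $|B(\mu)|/|\mu|$ is bounded below when $\mu$ stays in a
compact subset of the unit disk.

It remains to bound $|B(\mu)|$ from below as $|\mu|\to1$. Write the barycenter
of $\lambda_k^\mu$ as $\tau^k+(\tau^{k+1}-\tau^k)y_k$, with $y_k\in[0,1]$. Then
$B(\mu)=(\tau-1)\sum_k\tau^{2k}y_k$, and therefore
$|B(\mu)|\ge\frac32|y_k-y_l|$ for all $k,l$.

The smallest angle of $\Delta_\mu$ tends to $0$; by symmetry we may assume that
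it is at the vertex $a_0$. Let $\ell\le\ell'$ be the lengths of the two sides
at $a_0$. The third side is the shortest, so $\ell'\le2\ell$, and it lies at
distance at least $(1-o(1))\ell$ from $a_0$. For fixed $\eta>0$, the points
within distance $(1-\eta)\ell$ of $a_0$ are separated from the third side by an
annular sector whose opening tends to $0$. Their extremal distance to that side
tends to infinity, so the mass that $\lambda_0$ and $\lambda_2$ give to them
tends to $0$. The numbers $y_0$ and $1-y_2$ are the mean distances to $a_0$
under these two measures, relative to the lengths of the sides. One of them is
therefore at least $1-o(1)$, and the other at least $\frac12-o(1)$. This gives
$y_0-y_2\ge\frac12-o(1)$, as needed.
\end{proof}

\end{document}
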